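\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Point--surface incidences without partitioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zahl proved that $m$ points and $n$ algebraic surfaces of bounded degree in $\R^3$, with $k$ degrees of freedom, have $O(m^{\frac{2k}{3k-1}}n^{\frac{3k-3}{3k-1}}+m+n)$ incidences. The known proofs use several levels of polynomial partitioning and a good deal of algebraic geometry. We give a self-contained proof by linear algebra, in about two pages, in which one orthogonal projection replaces all the partitions. The proof works unchanged in every dimension and over the complex numbers.
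\end{abstract}

\maketitle

\section{Introduction}

We give a short proof of the following theorem. As in \cite{Zahl}, a surface of degree at most $\Delta$ is the zero set of a polynomial of degree at most $\Delta$.

\begin{theorem}[Zahl \cite{Zahl}]\label{thm:zahl}
Let $k\ge3$. Consider $m$ points and $n$ smooth algebraic surfaces of degree at most $\Delta$ in $\R^3$. Suppose that any three of the surfaces have at most $b$ common points, and that any $k$ points lie on at most $b$ of the surfaces. Then the number of incidences is
\[
O_{k,b,\Delta}\bigl(m^{\frac{2k}{3k-1}}n^{\frac{3k-3}{3k-1}}+m+n\bigr).
\]
In particular, $m$ points and $n$ spheres, no three of which share a circle, have $O((mn)^{3/4}+m+n)$ incidences.
\end{theorem}

\subsection*{Previous work}
Clarkson, Edelsbrunner, Guibas, Sharir and Welzl \cite{CEGSW} proved the bound for spheres up to a slowly growing factor. Zahl's proof starts from the polynomial partition of Guth and Katz \cite{GK}. Most of its work concerns the points on the zero set of the partitioning polynomial. These need a second partition on each irreducible component, and then an analysis of the curves where the two zero sets meet. Kaplan, Matou\v{s}ek, Safernov\'a and Sharir \cite{KMSS} independently treated unit spheres, also with two partitions.

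Basu and Sombra \cite{BS} proved the analogue in $\R^4$ with three partitions. Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ} treated every $\R^d$ with partitions of constant degree, but lost an $\varepsilon$ in the exponent. Walsh \cite[Corollary~1.7]{Walsh} proved the bound in every $\R^d$ with no loss, assuming neither smoothness nor the condition on triples. His proof develops partitioning, and bounds for connected components, on varieties of arbitrary degree. Tidor and Yu \cite{TY} built a general multilevel partition on his work.

In the plane, Lewko \cite{Lewko} and Miao and Xie \cite{MX} recently proved the Szemer\'edi--Trotter theorem without partitioning, using interpolation and B\'ezout-type bounds; see also \cite{Yu}. Le Quang-Ham \cite{Le} extended Lewko's method to two-parameter families of plane curves. These results do not cover Theorem~\ref{thm:zahl}, and our method is different. For curves with $k$ degrees of freedom in $\C^2$, Sheffer, Szab\'o and Zahl \cite{SSZ} obtained the expected bound with an $\varepsilon$ loss.

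\subsection*{What is new}
The contribution is the proof. It uses no ham sandwich theorem, no cell decomposition, no bound on connected components and no B\'ezout theorem. It never factors a polynomial, and it does not treat degenerate configurations separately. Its tools are the Cauchy--Binet formula, Lagrange multipliers, compactness, rank--nullity and the Cauchy--Schwarz inequality. With no extra work it gives the following statement.

\begin{theorem}\label{thm:main}
Let $d,k\ge2$ and $b,\Delta\ge1$ be integers. Let $P\subset\C^d$ be a set of $m$ points, let $f_1,\dots,f_n\in\C[x_1,\dots,x_d]$ have degree at most $\Delta$, and put $A_i=\{p\in P:f_i(p)=0\}$. Suppose that any $k$ distinct points of $P$ lie together in $A_i$ for at most $b$ indices $i$. Then
\[
I:=\sum_{i=1}^n|A_i|=O_{d,k,b,\Delta}\bigl(m^{\frac{k(d-1)}{dk-1}}n^{\frac{d(k-1)}{dk-1}}+m+n\bigr).
\]
\end{theorem}

For real points this is Walsh's bound. To my knowledge, the complex case is new in this generality.

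The first assertion of Theorem~\ref{thm:zahl} follows by taking $d=3$ and $P\subset\R^3$. For the second, three collinear points lie on no sphere, and every sphere through three non-collinear points contains their circumcircle. So we may take $k=3$ and $b=\Delta=2$. A circle lies on at most two unit spheres, so we also recover the bound $O(m^{3/2})$ for unit distances in $\R^3$. A reader who wants only Theorem~\ref{thm:zahl} may replace $\C$ by $\R$ throughout.

\subsection*{The idea and its sources}
For a matrix $K$ with rows and columns indexed by $P$, write $K_A$ for the principal submatrix indexed by $A\subset P$. Suppose that $P$ were divided into $N$ cells of equal size, and let $K$ be the orthogonal projection onto the functions that are constant on each cell. Every diagonal entry of $K$ would be $N/m$, and $\rank K_A$ would be the number of cells that $A$ meets.

It turns out that the incidence count does not need the cells. It needs only a projection with constant diagonal for which the ranks of the matrices $K_{A_i}$ are small. We obtain one by projecting onto suitably weighted polynomials of low degree and passing to a limit.

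The weights come from the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. This is Lemma~\ref{lem:scale}, whose standard proof we include. The combination of rescaling with a trace--rank inequality comes from work on Sylvester--Gallai problems and locally correctable codes \cite{BDWY,DSW,DH}. The rank bound \eqref{eq:leak} below is the observation behind the Christoffel--Darboux formula for orthogonal polynomials. The final double count is a weighted form of that of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

\section{The projection}

We use the standard Hermitian inner product. The standard basis vectors are $e_p$, and $^*$ denotes the conjugate transpose. An orthogonal projection is a matrix $K$ with $K=K^*=K^2$. It satisfies $K_{pp}=\|Ke_p\|^2$ and $\tr K=\rank K$.

\begin{lemma}[Barthe, Forster]\label{lem:scale}
Let $1\le N<m$, and let $V$ be an $m\times N$ matrix whose $N\times N$ minors are all nonzero. Then there is a diagonal matrix $\Lambda$ with positive diagonal entries such that the orthogonal projection onto the column space of $\Lambda V$ has all diagonal entries equal to $N/m$.
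\end{lemma}

\begin{proof}
Let $v_1,\dots,v_m$ be the rows of $V$. For $s\in\R^m$ put $\Lambda=\diag(e^{s_p/2})$ and
\[
G=(\Lambda V)^*(\Lambda V)=\sum_pe^{s_p}v_p^*v_p .
\]
Write $V^J$ for the submatrix of $V$ with row set $J$. By the Cauchy--Binet formula,
\[
\det G=\sum_{|J|=N}|\det V^J|^2\exp\Bigl(\sum_{p\in J}s_p\Bigr),
\]
and every coefficient here is positive.

Restrict $s$ to the hyperplane $\sum_ps_p=0$. Since $N<m$, the $N$ largest coordinates of a nonzero $s$ have positive sum. By compactness and homogeneity, this sum is at least $c\|s\|$ for some $c>0$. Hence $\det G\to\infty$ as $\|s\|\to\infty$, and $\log\det G$ attains a minimum on the hyperplane. At the minimum, by Lagrange multipliers, the $m$ numbers
\[
\frac{\partial}{\partial s_p}\log\det G
=\tr\bigl(G^{-1}e^{s_p}v_p^*v_p\bigr)=e^{s_p}v_pG^{-1}v_p^*
\]
are equal. They are the diagonal entries of $(\Lambda V)G^{-1}(\Lambda V)^*$. This is the orthogonal projection onto the column space of $\Lambda V$, and its trace is $N$.
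\end{proof}

For an integer $t\ge1$, let $N=\binom{t+d-1}{d}$ be the number of monomials in $d$ variables of degree less than $t$. Put
\[
\theta=N/m,\qquad \rho=\Delta t^{d-1}.
\]
Note that $t^d/d!\le N\le t^d$. At most $\rho$ of these $N$ monomials have degree at least $t-\Delta$, since a monomial is determined by its degree and its first $d-1$ exponents.

\begin{lemma}\label{lem:proj}
Let $P\subset\C^d$ be any set of $m>N$ points. There is an orthogonal projection $K$ on $\C^P$, with all diagonal entries equal to $\theta$, that has the following property. If $f$ is a polynomial of degree at most $\Delta$ and $A=\{p\in P:f(p)=0\}$, then
\[
\rank K_A\le\rho+\theta|A|.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: constructing $K$.} We find an orthogonal projection $K$ with diagonal entries $\theta$ such that, for every $f$ of degree at most $\Delta$,
\begin{equation}\label{eq:leak}
\rank\bigl((\Id-K)FK\bigr)\le\rho,\qquad\text{where }F=\diag(f(p))_{p\in P}.
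\end{equation}
Let $V=(p^\alpha)_{p\in P,\,|\alpha|<t}$ be the $m\times N$ matrix of values of the monomials of degree less than $t$. Call $P$ \emph{generic} if all $N\times N$ minors of $V$ are nonzero.

If $P$ is generic, take $\Lambda$ from Lemma~\ref{lem:scale}, and let $K$ be the orthogonal projection onto the column space of $\Lambda V$. If $|\alpha|<t-\Delta$, then $fx^\alpha$ has degree less than $t$, so $F$ maps column $\alpha$ of $\Lambda V$ into the column space. Thus $(\Id-K)F$ annihilates all but at most $\rho$ of the columns. The columns span the image of $K$, so \eqref{eq:leak} holds.

Now let $P$ be arbitrary. Each $N\times N$ minor of $V$ is a nonzero polynomial in the coordinates of the points, because the $N!$ terms in its expansion are distinct monomials. So generic configurations are dense in $(\C^d)^m$. Take a sequence of them converging to $P$, with their points indexed by $P$. Their projections do not depend on $f$ and have bounded entries, so a subsequence converges to a matrix $K$. This limit is an orthogonal projection with diagonal entries $\theta$. For each $f$, the corresponding diagonal matrices converge to $F$. Having rank at most $\rho$ is a closed condition, so \eqref{eq:leak} holds in the limit.

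\smallskip
\emph{Step 2: bounding the rank.} From now on we use only the original points. Let $W\subset\C^P$ be the image of $K$, so that $\dim W=\tr K=N$. Consider the subspaces
\[
X=\{g\in W:Fg\in W\},\quad
Y=\{g\in W:g|_{P\setminus A}=0\},\quad
Z=\{g\in W:g|_A=0\}.
\]
The space $X$ is the kernel of $(\Id-K)FK$ on $W$, so $\dim X\ge N-\rho$ by \eqref{eq:leak}.

Let $L$ be the orthogonal projection onto $Y$. Then $L_{pp}=0$ for $p\notin A$. For $p\in A$ we have $L_{pp}=\|Le_p\|^2\le\|Ke_p\|^2=\theta$, because $Y\subset W$. Hence $\dim Y=\tr L\le\theta|A|$.

The zeros of $f$ in $P$ are exactly the points of $A$. So $F$ maps $X$ into $Z$, and the kernel of this map lies in $Y$. Therefore
\[
\dim Z\ge\dim X-\dim Y\ge N-\rho-\theta|A|.
\]
The restriction map $W\to\C^A$ has kernel $Z$, so its image has dimension at most $\rho+\theta|A|$. This image contains every column of $K_A$.
\end{proof}

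\section{Proof of Theorem~\ref{thm:main}}

If $m<2k$ then $I\le2kn$, so assume that $m\ge2k$ and $n\ge1$. Let $t$ be an integer with
\begin{equation}\label{eq:range}
1\le t\le\Bigl(\frac{m}{2k}\Bigr)^{1/d}.
\end{equation}
Then $k\theta\le1/2$, and in particular $N<m$. Take $K$ from Lemma~\ref{lem:proj}, and for $p,q\in P$ put
\[
w(p,q)=|K_{pq}|^2/\theta^2 .
\]
(In the model with cells, $w(p,q)$ is $1$ if $p$ and $q$ share a cell, and $0$ otherwise.) We have $|K_{pq}|=|\langle Ke_p,Ke_q\rangle|\le\theta$ and $\sum_q|K_{pq}|^2=\|Ke_p\|^2=\theta$. Hence
\begin{equation}\label{eq:w}
0\le w(p,q)\le1,\qquad\sum_{q\in P}w(p,q)=1/\theta .
\end{equation}
We split each $A_i$ into
\[
B_i=\Bigl\{p\in A_i:\sum_{q\in A_i}w(p,q)<k\Bigr\}
\]
and its complement, and count the two parts separately.

\subsection*{The points of $B_i$}
Every Hermitian matrix $H$ satisfies
\[
(\tr H)^2\le\rank H\cdot\tr(H^2)=\rank H\cdot\sum_{p,q}|H_{pq}|^2,
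\]
by Cauchy--Schwarz applied to its nonzero eigenvalues. Take $H=K_{B_i}/\theta$. Its diagonal entries are $1$ and its rank is at most that of $K_{A_i}$, so
\[
|B_i|^2\le\rank K_{A_i}\cdot\sum_{p,q\in B_i}w(p,q)\le(\rho+\theta|A_i|)\cdot k|B_i|.
\]
Thus $|B_i|\le k\rho+|A_i|/2$. Summing over $i$ gives
\begin{equation}\label{eq:light}
\sum_i|B_i|\le k\rho n+I/2 .
\end{equation}

\subsection*{The points of $A_i\setminus B_i$}
Give each tuple $(p_1,\dots,p_k)\in P^k$ the weight $\prod_{j=2}^kw(p_1,p_j)$. By \eqref{eq:w}, the total weight of all tuples is $m\theta^{1-k}$.

Fix $p_1\in A_i\setminus B_i$. The numbers $w(p_1,q)$ with $q\in A_i$ are at most $1$ and sum to at least $k$. If we exclude any $k-1$ or fewer points $q$, the remaining numbers still sum to at least $1$. Summing over $p_k,p_{k-1},\dots,p_2$ in turn, we see that the tuples of \emph{distinct} points of $A_i$ that begin with $p_1$ have total weight at least $1$.

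By hypothesis, a tuple of $k$ distinct points lies in $A_i$ for at most $b$ indices $i$. Therefore
\begin{equation}\label{eq:heavy}
\sum_i|A_i\setminus B_i|\le bm\theta^{1-k}=\frac{bm^k}{N^{k-1}} .
\end{equation}

\subsection*{Choosing $t$}
Add \eqref{eq:light} and \eqref{eq:heavy}, and use $N\ge t^d/d!$. For every integer $t$ satisfying \eqref{eq:range}, we get
\begin{equation}\label{eq:final}
I\le2k\Delta\,nt^{d-1}+2b\,(d!)^{k-1}\,\frac{m^k}{t^{d(k-1)}} .
\end{equation}
Let $t_0=(m^k/n)^{1/(dk-1)}$ and $t_1=(m/(2k))^{1/d}$, and take $t=\max\{1,\lfloor\min(t_0,t_1)\rfloor\}$. Then $t$ satisfies \eqref{eq:range}, and $\frac12\min(t_0,t_1)\le t\le\max(1,t_0)$. So \eqref{eq:final} gives
\[
I=O_{d,k,b,\Delta}\Bigl(n+nt_0^{d-1}+\frac{m^k}{t_0^{d(k-1)}}+\frac{m^k}{t_1^{d(k-1)}}\Bigr).
\]
The two middle terms both equal $m^{\frac{k(d-1)}{dk-1}}n^{\frac{d(k-1)}{dk-1}}$, and the last equals $(2k)^{k-1}m$. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:zahl}. \qed

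\end{document}
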